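\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\p{\partial}
\def\om{\Omega}
\def\cN{\mathcal{N}}
\def\jx{\langle x\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{Backward Uniqueness for Leray--Hopf Solutions of 3D Navier--Stokes Equations in the Half-Space with Arbitrary Final Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that two suitable Leray--Hopf solutions of the 3D Navier--Stokes equations in the half-space, with the no-slip condition, coincide on $[0,T]$ if they coincide at time $T$. The final datum is arbitrary, both solutions may be singular at or before time $T$, and agreement outside a bounded set suffices. In particular, a blow-up profile determines the solution that produced it. The proof shows that the boundary layer along the wall forces every multipole of the pressure difference to vanish. This makes exponential weights admissible in spite of the non-local pressure.
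\end{abstract}

\section{Introduction}

This paper is concerned with weak solutions of the 3D Navier--Stokes equations in the half-space $\om=\{x=(x',x_3)\in\R^3:x_3>0\}$:
\begin{equation}\label{ns}
\begin{cases}
\p_tu-\Delta u+u\cdot\nabla u+\nabla p=f,\qquad \dv u=0&\text{in }\om\times(0,T),\\
u=0&\text{on }\p\om\times(0,T).
\end{cases}
\end{equation}
The force $f$ is smooth on $\overline\om\times[0,T]$ and has bounded support. It may be zero.

The backward uniqueness (BU) property holds in a class of solutions if $u(T)$ determines $u$ on $[0,T]$ within that class. We study it in the energy class, where the question is whether two different flows can merge at a singularity.

\subsection{Background}

For regular solutions, (BU) goes back to Lions--Malgrange \cite{LM} and Bardos--Tartar \cite{BT}. Lei, Yang and Yuan \cite{LYY} proved it for bounded mild solutions with bounded vorticity of the forced equations in $\R^3$, with non-trivial final data. Without a force it also follows from analyticity in time \cite{DZ}. These arguments use bounds on the solutions in the whole domain up to time $T$.

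For solutions which may be singular, the basic result is that of Escauriaza, Seregin and \v Sver\'ak \cite{ESS1,ESS2}; see \cite{Se2,BS} for the half-space. It applies when the final datum is \emph{zero}. The vorticity then satisfies a closed differential inequality far from the singular set, and Carleman estimates show that it vanishes there.

That argument does not apply to the difference $w=u_1-u_2$ of two non-trivial solutions. The equation for $\curl w$ contains terms such as $w\cdot\nabla\curl u_2$, and $w$ feels the singular region instantly through the pressure. As emphasized in \cite{LYY}, Carleman weights lie outside the range of Calder\'on--Zygmund theory, and the weights used there are polynomial. Polynomial weights of a fixed order cannot suppress the influence of a singular region. To our knowledge, the following question has remained open in every three-dimensional domain.

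\begin{center}
(Q)\quad Can two different suitable Leray--Hopf solutions with the same smooth force\\ have the same value at time $T$?
\end{center}

Recent work gives the question more weight. Forward uniqueness fails for Leray--Hopf solutions in $\R^3$ \cite{ABC,HWY,HQSZ}, and finite-time blow-up with a smooth force has been reported in \cite{OAI,LR}. None of these results is used below.

\subsection{Main Result}

We show that in the half-space the answer to (Q) is no.

\begin{theorem}\label{main}
Let $u_1,u_2$ be suitable Leray--Hopf solutions of \eqref{ns} with the same force. If $u_1(\cdot,T)=u_2(\cdot,T)$ outside a bounded set, then $u_1(\cdot,t)=u_2(\cdot,t)$ in $\om$ for all $0\le t\le T$.
\end{theorem}

\begin{remark}
The initial data are arbitrary in $L^2_\sigma(\om)$. There is no assumption on the rate of blow-up, on critical norms, or on the rate of spatial decay. Suitability is used only to know that, at positive times, the solutions are bounded near spatial infinity. The theorem holds for all Leray--Hopf solutions with that property.
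\end{remark}

Part (ii) of the next statement is the analogue, for weak solutions, of the application given in \cite{LYY}.

\begin{corollary}\label{coro}
Let $u$ be a suitable Leray--Hopf solution of \eqref{ns}.

(i) If $u(T)$ is also the final value of a Leray--Hopf solution with the same force which is bounded on $\om\times[\delta,T]$ for all $\delta>0$, then $u$ has no singular point in $\overline\om\times(0,T]$.

(ii) If $f=0$ and $u(T)$ is axi-symmetric about the $x_3$-axis, or axi-symmetric without swirl, then so is $u(t)$ for all $t\in[0,T]$.
\end{corollary}

\begin{proof}
Part (i) follows from the theorem and the remark. For (ii), let $S\in O(2)$ act on $x'$. Then $S^{-1}u(Sx,t)$ is again a suitable Leray--Hopf solution, so it equals $u$ if it does so at time $T$. Invariance under $SO(2)$ is axial symmetry. Invariance under $O(2)$ is axial symmetry without swirl.
\end{proof}

Our argument takes place near spatial infinity, and the wall is essential to it.

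\begin{example}\label{ex}
For any smooth $a(t)$, the field $u=a(t)\nabla|x|^{-1}$ solves the unforced Navier--Stokes equations in $\R^3\setminus B_1$. It is bounded, has finite energy, and vanishes at time $T$ if $a(T)=0$.
\end{example}

We do not settle (Q) in $\R^3$ or in bounded domains.

\subsection{Main Ingredients}

\textit{(a) The wall detects the pressure.} The singular region acts on the far field through multipoles with time-dependent coefficients, as in Example \ref{ex}. Each multipole drives a boundary layer along the whole wall, and this layer has to disappear at time $T$. A drift of finite energy is too sparse to cancel it. By testing with oscillating solutions of the adjoint Stokes system, we find that the Laplace transform of each coefficient decays so fast that the coefficient vanishes (Lemma \ref{probe}). It follows that $w$ decays faster than any power of $|x|$ on a fixed time interval.

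\textit{(b) Exponential weights up to the wall.} Once the multipoles vanish, the pressure can be estimated with weights that are convex in $\log|x|$, as in strong unique continuation \cite{KT}. This estimate loses a factor which is unbounded in $x$. We recover the loss from a weighted Stokes estimate in which only the mollified pressure appears, multiplied by a decaying factor (Theorem \ref{stokes}). Its proof uses a localized form of Ukai's transformation \cite{Uk}. Pairing a convex temporal weight with a slowly varying spatial weight, and exploiting the divergence form of the nonlinearity, are ideas from \cite{LYY}. Here the strength of the temporal weight depends on $x$. The outcome is exponential decay of $w$.

\textit{(c) From exponential decay to vanishing.} We tilt the weight $c|x|$ slowly in the direction $x_3$, which gives super-exponential decay in $x_3$. A half-space Carleman argument in the spirit of \cite{ESS2} can then absorb the non-local terms.

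\subsection{Structure of the Paper}

Section \ref{pre} recalls the known results we use and removes the singular region from the equation for $w$. Section \ref{carl} contains the weighted estimates. Theorem \ref{main} is proved in Section \ref{pf}.

\textit{Notations.} We write $A\lesssim B$ if $A\le CB$, and $A\approx B$ if also $B\lesssim A$. In Sections \ref{carl} and \ref{pf} the implied constant is absolute unless we say otherwise. We set $r=|x|$, $\jx=(1+r^2)^{1/2}$ and $L=\p_t+\Delta$. Tangential components and derivatives are denoted by $w'$, $\nabla'$, $\Delta'$, and $|D'|=(-\Delta')^{1/2}$. Surface measure on $\p\om$ is $\delta_{\p\om}$.

\section{Preliminary}\label{pre}

\begin{definition}
A \emph{Leray--Hopf solution} is a weak solution $u\in C_w([0,T];L^2_\sigma(\om))\cap L^2(0,T;H^1_0(\om))$ of \eqref{ns} which satisfies the energy inequality from time $0$ and from almost every later time. It is \emph{suitable} if it satisfies the local energy inequality up to the boundary, as in \cite{CKN,Se1}.
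\end{definition}

We use the following known facts.

\textit{(F1) Maximal regularity} \cite{GS}. For the Stokes system in $\om$ with zero initial datum and source in $L^a_tL^b_x$, $1<a,b<\infty$, the functions $\p_tu,\nabla^2u,\nabla p$ lie in $L^a_tL^b_x$. For $a=b=2$ a solenoidal datum in $H^1_0$ is allowed. In particular, Leray--Hopf solutions have $\p_tu,\nabla^2u,\nabla p\in L^{3/2}(\delta,T;L^{9/8})$ for all $\delta>0$.

\textit{(F2) $\varepsilon$-regularity} \cite{CKN,Se1,Ts}. Let $Q_\rho$ be an interior parabolic cylinder, or a half-cylinder centered on the wall. If $u$ is suitable and $\rho^{-2}\int_{Q_\rho}(|u|^3+|p-c(t)|^{3/2})$ is below an absolute constant, then $|u|\le C/\rho$ on $Q_{\rho/2}$. Since $u\in L^3_{t,x}$, (F1) and Poincar\'e's inequality show that for each $\delta>0$ the solution is bounded on $(\om\setminus B_R)\times[\delta,T]$ for some $R$.

\textit{(F3) Interior regularity} \cite{Sr,Ts}. If $f=0$ and $|u|\le M$ in an interior cylinder $Q_\rho$ with $\rho\le1$, then $|\nabla^ju|\le C(j,M)\rho^{-j}$ in $Q_{\rho/2}$ for all $j$.

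\textit{(F4) Regular times} \cite{Ga1}. A Leray--Hopf solution is smooth in $\om\times I$ for an open set $I\subset(0,T)$ of full measure.

\textit{(F5) Unique continuation} \cite{FL,Fa}. Let $I$ be an interval and let $U$ be a smooth solenoidal solution of $\p_tU-\Delta U+a\cdot\nabla U+bU+\nabla\pi=0$ in $\om\times I$, with a smooth vector $a$ and a smooth matrix $b$. If $U=0$ in $O\times I$ for a non-empty open set $O$, then $U=0$ in $\om\times I$.

\medskip
Let $u_1,u_2$ be as in Theorem \ref{main}, and let $\delta_0$ be a small absolute constant. We reverse time and rescale, replacing $u_i$ by $\lambda u_i(\lambda x,T-\lambda^2t)$ with $\lambda$ small. Then $U=u_1-u_2$ satisfies
\begin{equation}\label{Ueq}
LU=\nabla\pi+u_1\cdot\nabla U+U\cdot\nabla u_2\quad\text{in }\om\times(0,3).
\end{equation}
By (F2) and (F3), there is $R_0\ge1$ such that $U(x,0)=0$ for $|x|\ge R_0$ and
\begin{equation}\label{small}
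|\nabla^ju_i|\le\delta_0(1+x_3^{-j})\qquad\text{for }|x|\ge R_0,\quad 0\le j\le4.
\end{equation}
All higher spatial derivatives are bounded for $x_3\ge R_0$. Put
\[
E=1+\|u_1\|_{L^\infty L^2}+\|u_2\|_{L^\infty L^2},\qquad g(t)=3e^{-t}-2 .
\]
The number $E$ may be large. Note that $g(0)=1$, $g\ge\frac12$ on $[0,\frac16]$, and $g\le-1$ on $[\frac32,2]$. On $[-1,3]$ we have $-g'=g''\approx1$. Fix a smooth $\theta(t)$ with $\theta=1$ for $t\le\frac32$ and $\theta=0$ for $t\ge2$. Let
\[
\mathcal W=\{y\in H^1(0,2;L^2(\om))\cap L^2(0,2;H^2\cap H^1_0(\om)):\ y(0)=y(2)=0\}.
\]

We extend pressures and tangential components evenly across the wall, and normal components oddly. If $v$ is solenoidal and vanishes on the wall, then $N=\p_3v|_{\p\om}$ is tangential, and the Laplacian of the extension contains the extra term $2N\delta_{\p\om}$.

\begin{lemma}\label{cut}
There are $R_1\ge R_0$, a solenoidal $w\in\mathcal W$ with $w=\theta U$ for $|x|\ge R_1$, and $q$ with $\nabla q\in L^2_{t,x}$, such that
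\begin{equation}\label{weq}
Lw=\nabla q+F,\qquad F=\dv G+F_0+F_1 .
\end{equation}
Here $F_0\in L^2_{t,x}$ is supported in $B_{R_1}$, and $F_1\in L^2_tL^2_\sigma$ vanishes for $t\le\frac32$. The tensor $G$ vanishes on the wall and satisfies
\begin{equation}\label{G}
|G|\le(|u_1|+|u_2|)|w|,\qquad|\dv G|\le C\delta_0\big(|\nabla w|+(1+x_3^{-1})|w|\big)
\end{equation}
with an absolute constant $C$.
\end{lemma}

\begin{proof}
We first show that $\p_tU,\nabla^2U,\nabla\pi\in L^2((\om\setminus B_R)\times(0,2))$ for some $R\ge R_0$. Choose $t_0\in(2,3)$ with $U(t_0)\in H^1_0$ and use the forward time $s=t_0-t$. By \eqref{small} and Hardy's inequality, the restriction of the nonlinear term in \eqref{Ueq} to $|x|\ge R_0$ lies in $L^2_{s,x}$. This part and the datum $U(t_0)$ are covered by (F1). What remains solves
\[
\p_sv-\Delta v+\nabla\varpi=h,\qquad\dv v=0,\qquad v|_{\p\om}=0,\qquad v|_{s=0}=0,
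\]
where $h\in L^2_sL^1_x\cap L^{3/2}_sL^{9/8}_x$ is supported in $B_{R_0}$.

Take the Fourier transform in $x'$ and put $k=|\xi'|$. We have $(k-\p_3)(k+\p_3)\hat\varpi=-\widehat{\dv h}$. Therefore Ukai's unknown $\hat v'+i\xi'\hat v_3/k$ solves the Dirichlet heat equation with source
\[
h^\sharp=\hat h'+\frac{i\xi'}k\int_{x_3}^\infty e^{-k(y-x_3)}(i\xi'\cdot\hat h'+k\hat h_3)(y)\,dy .
\]
Hence $n=\p_3v'|_{\p\om}$ is given by
\[
\hat n(\xi',s)=\int_0^s\!\!\int_0^\infty\mathcal K(y,s-\sigma)e^{-k^2(s-\sigma)}h^\sharp(\xi',y,\sigma)\,dy\,d\sigma,\qquad\mathcal K(y,s)=\frac{y\,e^{-y^2/4s}}{\sqrt{4\pi}\,s^{3/2}} .
\]
The operator with kernel $\mathcal K$ maps $L^2_sL^1_y$ to $L^2_s$, because its adjoint is bounded, uniformly in $y$, by the Hardy--Littlewood maximal function. Since $\|h^\sharp(\xi',\cdot,s)\|_{L^1}\lesssim\|h(s)\|_{L^1}$, we get $n\in L^2_sH^{-2}(\R^2)$.

The symbols in $\xi'$ which occur are $e^{-k^2a}$ and $m(\xi')e^{-k^2a-kb}$, where $a,b\ge0$ and $m$ is homogeneous of degree one and smooth away from $0$. Their kernels and the gradients of their kernels are $O(|x'|^{-2})$ for $|x'|\ge1$, uniformly in $a,b$. The same maximal estimate therefore gives $\|(n,\nabla'n)(x',\cdot)\|_{L^2_s}\lesssim|x'|^{-2}$ for $|x'|\ge R_0+1$. Thus $n=n_1+n_2$, where $n_1\in L^2_sH^{-2}$ has compact support and $n_2\in L^2_sH^1$.

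After reflection, $\nabla\varpi=\nabla\Delta^{-1}\dv(h-2n\delta_{\p\om})$. The contribution of $n_2$ is bounded on the Fourier side by $Cke^{-kx_3}|\hat n_2|$, so it is in $L^2_{s,x}$. Outside a ball, the contributions of $h$ and $n_1$ are at most $|x|^{-3}$ times a function in $L^2_s$. So $\nabla\varpi\in L^2_{s,x}$ outside a ball. Local regularity for the Dirichlet heat equation proves the claim.

Now let $\chi$ be a smooth cut-off which vanishes in $B_R$ and equals $1$ outside $B_{R+1}$. On the half-annulus $D=\om\cap\{R<r<R+1\}$, the function $\nabla\chi\cdot U$ is in $H^1_0(D)$ and has mean zero. Let $\mathcal B$ be Bogovski\u\i's right inverse of the divergence on $D$. On functions of mean zero it maps $L^2$ to $H^1_0$ and $H^1_0$ to $H^2_0$ \cite{Ga2}. Normalize $\pi$ to have mean zero on $D$, and set
\[
\tilde U=\chi U-\mathcal B(\nabla\chi\cdot U),\quad w=\theta\tilde U,\quad q=\theta\chi\pi,\quad F_1=\theta'\tilde U,\quad G=\chi_1(u_1\otimes w+w\otimes u_2).
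\]
Here $\chi_1$ is a cut-off which vanishes in $B_{R+1}$ and equals $1$ outside $B_{R+2}$. The remaining terms form $F_0$, and $R_1=R+2$.
\end{proof}

From now on $N=\p_3w|_{\p\om}$, which is in $L^2_{t,x'}$. Fix a radial $\eta\in C_c^\infty(B_1)$ with integral one. Reflecting \eqref{weq} and taking the divergence gives, in $\R^3$,
\begin{equation}\label{press}
-\Delta q=\dv X,\qquad X=F+2N\delta_{\p\om}.\qquad\text{We put }H=\eta*\nabla q .
\end{equation}
For a harmonic polynomial $P$ which is even in $x_3$, define the \emph{multipole coefficient}
\begin{equation}\label{moment}
M_P(t)=\int_\om(F_0\cdot\nabla P-G:\nabla^2P)\,dx+\int_{\p\om}N\cdot\nabla P\,dx',
\end{equation}
whenever the integrals converge absolutely.

\section{Weighted $L^2$ Estimates}\label{carl}

We repeatedly use the following identity in one variable. For real $d$ and decaying $A$,
\begin{equation}\label{ode}
\int|A'+dA|^2=\int|A'|^2+\int(d^2-d')|A|^2 .
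\end{equation}
For a function $\beta(x)$, let $\|h\|_\beta=\|e^{\beta(x)g(t)}h\|_{L^2_{t,x}}$. The spatial integral is over $\om$, or over $\p\om$ for traces. We call a radial function $\beta$ \emph{admissible} if $\beta\ge\beta_0$ and $0\le\p_r\beta\le\varepsilon_0$. The large constant $\beta_0$ and the small constant $\varepsilon_0$ are absolute and are fixed in the next two proofs.

\subsection{Estimates up to the Wall}

\begin{lemma}\label{heat}
Let $\beta$ be admissible, let $y\in\mathcal W$ satisfy $\|y\|_\beta+\|\nabla y\|_\beta<\infty$, and let $Ly=f_0+f_1$. Then
\[
\|y\|_\beta+\|\nabla y\|_\beta+\|\p_3y|_{\p\om}\|_\beta\lesssim\|f_0\|_\beta+\sum_{j\le3}\|\beta^{-1/2}\nabla^jf_1\|_\beta .
\]
\end{lemma}

\begin{proof}
\textit{Constant $\beta$ and $f_1=0$.} In this case we allow $y$ to be supported in $-1\le t\le3$. Take the Fourier transform in $x'$ and the sine transform in $x_3$. Apply \eqref{ode} to $A=e^{\beta g}\hat y$ with $d=-|\xi|^2-\beta g'$. This gives
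\[
\iint D^2|A|^2\,d\xi\,dt\lesssim\|f_0\|_\beta^2,\qquad D=\big||\xi|^2+\beta g'\big|+\sqrt\beta\gtrsim1+|\xi| .
\]
The trace is a multiple of $\int_0^\infty\xi_3\hat y\,d\xi_3$. It is controlled by Cauchy--Schwarz, since with $a=-\beta g'-|\xi'|^2\le C\beta$,
\[
\int_0^\infty\frac{\xi_3^2}{D^2}\,d\xi_3=\frac12\int_0^\infty\frac{\sqrt\sigma\,d\sigma}{(|\sigma-a|+\sqrt\beta)^2}\lesssim1 .
\]

\textit{Constant $\beta$ and general $f_1$.} Extend $y,f_0,f_1$ by zero in time. Take a partition of unity $\chi_j(t)$ on $[0,2]$ at scale $\beta^{-1/2}$. Take cut-offs $\tilde\chi_j$ at the same scale which equal $1$ on the support of $\chi_j$. On the support of $\tilde\chi_j$ we have $e^{\beta g(t)}\approx c_je^{-b_jt}$ with $b_j\approx\beta$. Let $h_j(\lambda)$ be the two-sided Laplace transform of $\chi_jf_1$ on the line $\operatorname{Re}\lambda=b_j$. Choose $m$ with $m^2=-\lambda$ and $\operatorname{Re}m\ge0$, and let $z_j$ have the transform
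\[
\lambda^{-1}\big(h_j-h_j|_{\p\om}\,e^{-(m+1)x_3}\big).
\]
Then $z_j=0$ on the wall, and $Lz_j-\chi_jf_1$ has the transform
\[
\lambda^{-1}\big(\Delta h_j-(\Delta'+2m+1)h_j|_{\p\om}\,e^{-(m+1)x_3}\big).
\]
Note that $|m|^2=|\lambda|\gtrsim\beta$. By Plancherel's theorem with the weight $e^{-b_jt}$, the $L^2$ norms of
\[
Lz_j-\chi_jf_1,\qquad\sqrt\beta\,z_j,\qquad\nabla z_j,\qquad\p_3z_j|_{\p\om}
\]
are at most $C\beta^{-1/2}$ times the $L^2_tH^3_x$ norm of $\chi_jf_1$. Since $|\tilde\chi_j'|\lesssim\sqrt\beta$, the first case applied to $y-\sum\tilde\chi_jz_j$ gives the result.

\textit{Variable $\beta$.} Use a spatial partition of unity at scale $1/\varepsilon_0$. On each piece $\beta$ is constant up to $O(1)$. The commutators with $\Delta$ are $O(\varepsilon_0)(|y|+|\nabla y|)$, and they are absorbed after summation if $\varepsilon_0$ is small.
\end{proof}

For the function $w$ of Lemma \ref{cut}, put
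\[
\cN_\beta=\|w\|_\beta+\|\nabla w\|_\beta+\|N\|_\beta .
\]

\begin{theorem}\label{stokes}
If $\beta$ is admissible and $\cN_\beta<\infty$, then
\[
\cN_\beta\lesssim\|\beta^{-1/2}H\|_\beta+\|F_0+F_1\|_\beta .
\]
\end{theorem}

\begin{proof}
Let $\rho=(1-\Delta')^{1/2}$, and define inverses of $\rho\mp\p_3$ by
\[
T_-h=\int_{x_3}^\infty e^{-(y-x_3)\rho}h(y)\,dy,\qquad T_+h=\int_0^{x_3}e^{-(x_3-y)\rho}h(y)\,dy .
\]
The operators $\rho^{-1}$, $\nabla'\rho^{-1}$ and $\rho T_\pm$ are Fourier multipliers whose symbols are bounded and holomorphic for $|\operatorname{Im}\xi|\le\frac14$. So their $L^2$ norms between unit cubes at distance $d$ are $O(e^{-d/4})$. By Schur's test they are bounded for the weights $e^{\beta g}$ and $\beta^{-1/2}e^{\beta g}$, if $\varepsilon_0$ is small. Except for $\rho T_+$, they commute with all derivatives in $\om$.

Set $Z=w'+\nabla'\rho^{-1}w_3$ and $Y=\rho^{-2}w_3$. Both belong to $\mathcal W$. From $\dv w=0$ we get
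\[
N=\p_3Z|_{\p\om},\qquad(\rho+\p_3)w_3=\rho Y-\nabla'\cdot Z .
\]
Applying $\rho T_+$ to the second identity controls $\rho w_3$, hence also $\p_3w_3$, and then $w'$ and $\nabla w'$. Therefore
\begin{equation}\label{ZY}
\cN_\beta\approx\|(Z,Y)\|_\beta+\|\nabla(Z,Y)\|_\beta+\|\p_3Z|_{\p\om}\|_\beta .
\end{equation}
In $\om$ we have $(\rho-\p_3)(\rho+\p_3)q=q+\dv F$. Applying $\nabla'$ and $T_-$, and using \eqref{weq}, we obtain
\begin{align*}
LZ&=F'+\nabla'\rho^{-1}T_-(\nabla'\cdot F'+\rho F_3)+\rho T_-(\rho^{-2}\nabla'q),\\
LY&=\rho^{-2}F_3+\rho^{-2}\p_3q .
\end{align*}

Let $\Gamma=1/(4\pi r)$ and $\Gamma_0=\Gamma-\eta*\eta*\Gamma$. By the mean value property, $\Gamma_0$ is supported in $B_2$. From \eqref{press},
\[
\nabla q=\eta*H+\nabla\dv(\Gamma_0*F)+2\nabla\dv(\Gamma_0*N\delta_{\p\om}).
\]
We put the contribution of the first term into $f_1$ in Lemma \ref{heat}. It costs $C\|\beta^{-1/2}H\|_\beta$. The second term is given by an $L^2$-bounded operator with compactly supported kernel. We put its contribution into $f_0$.

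For the third term, note that $n\mapsto\Gamma_0*n\delta_{\p\om}$ maps $L^2(\R^2)$ to $H^1(\R^3)$, because $|\hat\Gamma_0|\lesssim(1+|\xi|^2)^{-1}$. This map commutes with $\nabla'$, and the Laplacian of its value in $\om$ is the smooth function $\eta*\eta*n\delta_{\p\om}$. So it maps $H^2(\R^2)$ to $H^3(\om)$, and it does so with weights by the compact support of $\Gamma_0$. Taking $n=\rho^{-2}N$, we see that the third term contributes a source $h$ with $\|h\|_\beta+\|\nabla h\|_\beta\lesssim\|N\|_\beta$. Let $h_\delta$ be a mollification at scale $\delta=\beta_0^{-1/6}$ of the even extension of $h$. Putting $h-h_\delta$ into $f_0$ and $h_\delta$ into $f_1$ costs $C(\delta+\beta_0^{-1/2}\delta^{-2})\|N\|_\beta$.

Lemma \ref{heat} and \eqref{ZY} now give
\[
\cN_\beta\lesssim\|F\|_\beta+\|\beta^{-1/2}H\|_\beta+\beta_0^{-1/6}\cN_\beta .
\]
Finally, $\|\dv G\|_\beta\lesssim\delta_0\cN_\beta$ by \eqref{G} and Hardy's inequality. We take $\beta_0$ large and $\delta_0$ small.
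\end{proof}

\subsection{Estimates for the Pressure}

Let $Y$ run over a real orthonormal basis of the spherical harmonics which are even in $x_3$. If $Y$ has degree $l$, put $P_Y=r^lY$ and $\mu=l+\frac12$. We regard radial functions also as functions of $s=\log r$. For a weight $\varphi(x)$ and a fixed time, let
\[
D_\varphi=\|e^\varphi G\|_{L^1(\om)}+\|e^\varphi F_0\|_{L^1(\om)}+\|e^\varphi N\|_{L^2(\p\om)} .
\]

\begin{lemma}\label{ell}
For almost every $t\le\frac32$ there are functions $a_Y(s)$, $f_Y(s)$ with
\begin{equation}\label{aY}
a_Y(s)=\mu\int_{-\infty}^se^{-\mu(s-\sigma)}f_Y(\sigma)\,d\sigma
\end{equation}
such that, for every radial $\varphi$ with $0\le\p_r\varphi\le1$,
\begin{align}
\|e^\varphi H\|_{L^2}^2&\lesssim D_\varphi^2+\sum_Y\|e^\varphi a_Y\|_{L^2(ds)}^2,\label{Hest}\\
\sum_Y\|(1+r/\mu)^{1/4}e^\varphi f_Y\|_{L^2(ds)}^2&\lesssim D_\varphi^2 .\label{gain}
\end{align}
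If $D_\varphi<\infty$ for $e^\varphi=\jx^\gamma$ with some $\gamma>l$, then $\mu\int_\R e^{\mu\sigma}f_Y\,d\sigma=2M_{P_Y}(t)$.
\end{lemma}

\begin{proof}
At these times $F_1=0$. Let $\tilde X=\eta*X\in L^2(\R^3)$, so that $H=-\nabla\Pi$ with $\Pi=\Delta^{-1}\dv\tilde X$. With $P_Y^*=r^{-l-1}Y$, define
\[
a_Y=r^{-\mu}\int_{|y|<r}\tilde X\cdot\nabla P_Y\,dy,\qquad c_Y=r^\mu\int_{|y|>r}\tilde X\cdot\nabla P_Y^*\,dy,
\]
\[
f_Y=\frac{r^{3/2}}\mu\int_{\mathbb S^2}\tilde X(r\omega)\cdot\nabla P_Y(\omega)\,d\omega .
\]
Define $f_Y^*$ in the same way with $P_Y^*$. Then \eqref{aY} holds, and $c_Y(s)=\mu\int_s^\infty e^{-\mu(\sigma-s)}f_Y^*\,d\sigma$. The last assertion of the lemma follows from $\eta*P_Y=P_Y$.

By the expansion of $\Gamma(x-y)$ in spherical harmonics, the $Y$-coefficient of $\Pi$ is $r^{-1/2}(a_Y+c_Y)/(2\mu)$. Differentiating it, we get
\[
r^3\int_{\mathbb S^2}|H|^2\lesssim r^3\int_{\mathbb S^2}|\tilde X|^2+\sum_Y(a_Y^2+c_Y^2).
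\]
Each of the families $\{\nabla P_Y\}$ and $\{\nabla P_Y^*\}$ is orthogonal on $\mathbb S^2$, with norms $O(\mu)$. Since $\varphi$ is non-decreasing, Young's inequality gives $\|e^\varphi c_Y\|\le\|e^\varphi f_Y^*\|$. Also $\|e^\varphi\tilde X\|_{L^2}\lesssim D_\varphi$. This proves \eqref{Hest}.

Let $\Pi_n$ be the projection of $L^2(\mathbb S^2)$ onto degrees at most $n$. We claim that there is a function $e(r)$ such that, for all $n\ge1$,
\begin{equation}\label{proj}
\|\Pi_n\tilde X(r\,\cdot)\|_{L^2(\mathbb S^2)}^2\lesssim\min(1,n/r)\,e(r),\qquad\int e^{2\varphi}e(r)\,r^2dr\lesssim D_\varphi^2 .
\end{equation}
The components of $\nabla P_Y$ have degree $l-1$, so \eqref{gain} follows from \eqref{proj} by summing over dyadic ranges of $l$.

Only the case $r\ge2n$ of \eqref{proj} needs proof. The part $2\eta*N\delta_{\p\om}$ of $\tilde X$ is supported in the band $|\omega_3|\le1/r$. If $p$ has degree at most $n$, the trace inequality gives $\int|p|^2\lesssim n\|p\|^2_{L^2(\mathbb S^2)}$ on each circle of latitude in the band. By duality, $\Pi_n$ has norm $O(\sqrt{n/r})$ on functions supported there.

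For the remaining part $h=\eta*(\dv G+F_0)$ we use $\|\Pi_n\|_{L^1\to L^2}\lesssim n$. Its contribution to the left side of \eqref{proj} is at most $C(n/r)^2r^{-2}(\int_{|x|=r}|h|)^2$. A point mass at $y$ contributes $O(\mathbf 1_{|r-|y||\le1})$ to $\int_{|x|=r}|h|$. So Minkowski's inequality gives $\int e^{2\varphi}(\int_{|x|=r}|h|)^2dr\lesssim D_\varphi^2$, as required.
\end{proof}

\subsection{Interior Estimates}

In this subsection $u$ vanishes near the wall and at the ends of the time interval, and decays fast enough to justify integration by parts. Put $v=e^\varphi u$. Then $e^\varphi Lu=Jv+Kv$, where
\[
J=\Delta+|\nabla\varphi|^2-\varphi_t,\qquad K=\p_t-2\nabla\varphi\cdot\nabla-\Delta\varphi .
\]
We have the standard commutator identity
\begin{equation}\label{comm}
\begin{aligned}
\|e^\varphi Lu\|^2={}&\|Jv\|^2+\|Kv\|^2+4\int D^2\varphi(\nabla v,\nabla v)\\
&+\int\big(\varphi_{tt}-4\nabla\varphi\cdot\nabla\varphi_t+4D^2\varphi(\nabla\varphi,\nabla\varphi)-\Delta^2\varphi\big)v^2,
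\end{aligned}
\end{equation}
and, for any function $m(x)$,
\begin{equation}\label{mult}
\int m\big(|\nabla v|^2-(|\nabla\varphi|^2-\varphi_t)v^2\big)=-\int mv\,Jv-\int v\,\nabla m\cdot\nabla v .
\end{equation}
Deleting all time derivatives gives the corresponding identities for $\Delta$.

Let $0<c\le1$ and $\Lambda\ge1$. Let $\ell(r)$ be smooth, with $0\le\ell\le\Lambda$ and $|r^j\p_r^j\ell|\le\varepsilon_1c$ for $1\le j\le4$, where $\varepsilon_1$ is a small absolute constant. For $0\le t\le\frac16$ put
\begin{equation}\label{tilt}
\varphi=3cr+g(12t)\,b(x),\qquad b=cr+\ell(r)x_3 .
\end{equation}

\begin{lemma}\label{tilted}
Let $u$ be supported in $x_3\ge\Lambda^3$, with $\Lambda$ large depending on $c$. Then
\begin{equation}\label{t1}
\|e^\varphi\sqrt b\,u\|+\|e^\varphi\nabla u\|\lesssim\|e^\varphi Lu\|,\qquad\|e^\varphi b\,u\|\lesssim\|e^\varphi\sqrt b\,\nabla u\|+\|e^\varphi Lu\| .
\end{equation}
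At each time with $g(12t)\ge0$ we also have
\begin{equation}\label{t2}
\|e^\varphi u\|_{L^2_x}\le C(c)\|e^\varphi\sqrt r\,\Delta u\|_{L^2_x}.
\end{equation}
\end{lemma}

\begin{proof}
On the support of $u$ we have
\[
\varphi_{tt}\approx-\varphi_t\approx b\gg\Lambda^2,\qquad|\nabla\varphi|+|\nabla\varphi_t|\lesssim\Lambda,\qquad|D^j\varphi|\lesssim cr^{1-j}\quad(2\le j\le4).
\]
So \eqref{comm} bounds $\|Jv\|^2+\int bv^2$ by $C\|e^\varphi Lu\|^2+C\int r^{-1}|\nabla v|^2$. By \eqref{mult} with $m=1$, $\int|\nabla v|^2\lesssim\int bv^2+\|Jv\|^2$. These two bounds give the first inequality in \eqref{t1}. The second follows from \eqref{mult} with $m=b$.

For \eqref{t2} we use the identities for $\Delta$, with the weight $\psi=\varphi+\frac12\log r$ and $v=e^\psi u$. Let $e=x/r$. For some $c'\in[3c,4c]$,
\[
D^2\psi=\frac{c'}r(I-e\otimes e)+O\Big(\frac{\varepsilon_1c}r\Big),\qquad e\cdot\nabla\psi\ge c .
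\]
Put $\nu=\nabla\psi/|\nabla\psi|$ and $\vartheta=e\cdot\nu$. Since $(e\cdot\nabla v)^2\le(1-\vartheta^2)|\nabla v|^2+3|\nu\cdot\nabla v||\nabla v|$,
\begin{align*}
&|\nabla v|^2-(e\cdot\nabla v)^2+\big(|\nabla\psi|^2-(e\cdot\nabla\psi)^2\big)v^2\\
&\qquad\ge\tfrac12\big(|\nabla v|^2+|\nabla\psi|^2v^2\big)+(\vartheta^2-\tfrac12)\big(|\nabla v|^2-|\nabla\psi|^2v^2\big)-3|\nu\cdot\nabla v||\nabla v| .
\end{align*}
Divide by $r$ and integrate. For the middle term use \eqref{mult} with $m=(\vartheta^2-\frac12)/r$, for which $|\nabla m|\lesssim r^{-2}$. For the last term use $2|\nabla\psi|\,\nu\cdot\nabla v=-Kv-v\Delta\psi$. Both terms are bounded by
\[
C(c)\,(\|Jv\|+\|Kv\|+z)\,z,\qquad z=\|r^{-1}(|v|+|\nabla v|)\| .
\]
Since $r\ge\Lambda^3$, they are absorbed in \eqref{comm}, as are the $O(\varepsilon_1c/r)$ terms and $\Delta^2\psi$. We are left with $\int r^{-1}v^2\le C(c)\|e^\psi\Delta u\|^2$, which is \eqref{t2}.
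\end{proof}

\begin{lemma}\label{flat}
Let $1<p\le2$, $0<\tau\le1$, $\Lambda\ge1$ and $\varphi=(1+\Lambda(\tau-t)^2)x_3^p$. For functions $u$ and vector fields $V$ supported in $\{x_3\ge R(p),\ 0\le t\le\tau\}$,
\begin{align}
\|e^\varphi\sqrt\varphi\,u\|+\|e^\varphi\nabla u\|&\le C(p)\|e^\varphi Lu\|,\label{f1}\\
\|e^\varphi V\|+\|e^\varphi\nabla V\|&\le C(p)\|e^\varphi\sqrt\varphi\,(|\curl V|+|\dv V|)\| .\label{f2}
\end{align}
\end{lemma}

\begin{proof}
Constants in this proof depend on $p$. We have $D^2\varphi\ge0$, $-\nabla\varphi\cdot\nabla\varphi_t\ge0$ and $|\Delta^2\varphi|\lesssim\varphi/x_3^4$. Moreover,
\[
\varphi+|\varphi_t|+|\nabla\varphi|^2\lesssim\varphi_{tt}-\nabla\varphi\cdot\nabla\varphi_t .
\]
So \eqref{f1} follows from \eqref{comm} and from \eqref{mult} with $m=1$.

For \eqref{f2} fix $t$ and let $\psi=\varphi+\frac12\log\varphi$. Then $\p_3\psi\ge1$ and $(\p_3\psi)^2\lesssim\varphi\,\p_3^2\psi$. Take the Fourier transform in $x'$ of $\Delta V=\nabla\dv V-\curl\curl V$. With $k=|\xi'|$, this gives
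\[
(\p_3-k)(\p_3+k)\hat V=(\p_3-k)h_1+kh_2,\qquad|h_i|\lesssim|\widehat{\curl V}|+|\widehat{\dv V}| .
\]
We invert $\p_3-k$ by integrating from $+\infty$. As $\psi$ is increasing, $\|e^\psi(\p_3+k)\hat V\|\le\|e^\psi h_1\|+\|e^\psi h_2\|$. Now apply \eqref{ode} with $A=e^\psi\hat V$ and $d=k-\p_3\psi$. Since $(1+k)^2\lesssim\varphi\,(d^2+\p_3^2\psi)$, we obtain \eqref{f2}.
\end{proof}

\section{Proof of the Main Result}\label{pf}

We say that $\mathcal P(\kappa)$ holds if $\cN_\beta<\infty$ for $\beta=\kappa\log\jx$. Adding a bounded function to $\beta$ does not affect this property. By Lemma \ref{cut}, $\mathcal P(0)$ holds. The next lemma is the step that has no counterpart in $\R^3$.

\begin{lemma}\label{probe}
Assume $\mathcal P(\kappa)$. Let $P$ be a homogeneous harmonic polynomial of degree $l$, even in $x_3$. Then $M_P(t)=0$ for almost every $t>0$ with $\kappa g(t)>l$.
\end{lemma}

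\begin{proof}
We use induction on $l$. The case $l=0$ is trivial, so let $\kappa>l\ge1$. Fix $t_*>0$ with $\kappa g(t_*)=l+3\delta$ for some $\delta>0$, and define $t_1>t_*$ by $\kappa g(t_1)=l+\delta$. Fix an integer $m>\kappa+2$. Constants in this proof may depend on everything except $t$ and the large parameters $R$ and $\lambda$.

\textit{The test field.} The functions $\xi^\alpha$ and $|\xi|\xi^\alpha$ on $\R^2\setminus\{0\}$ are linearly independent, because $|\xi|$ is not a rational function. We can therefore prescribe finitely many Taylor coefficients of $b_0$ and of $|D'|b_0$ independently. Choose $b_0$ with $\hat b_0\in C_c^\infty(\R^2\setminus\{0\})$ and
\[
b_0=O(|x'|^{m+2}),\qquad|D'|b_0=P(x',0)+O(|x'|^m)\qquad\text{as }x'\to0 .
\]
The function $h_0=e^{-x_3|D'|}|D'|b_0$ is harmonic and decreases rapidly on $\overline\om$. Its normal derivative on the wall is $\Delta'b_0$. Comparing Cauchy data, we see that $h_0=P+O(|x|^m)$. Put
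\[
b=e^{t\Delta'}\big[R^{l+1}b_0(\cdot/R)\big],\qquad h=e^{-x_3|D'|}|D'|b=e^{t\Delta'}\big[R^lh_0(\cdot/R)\big],\qquad P_t=e^{t\Delta'}P .
\]
Then $P_t-P$ is an even harmonic polynomial of degree less than $l$. With $\nu=\jx/R$, for $j=1,2$ and $1\le i\le3$,
\begin{equation}\label{hb}
\begin{gathered}
|\nabla^j(h-P_t)|\lesssim\jx^{l-j}\min(1,\nu)^{m-l},\qquad|\nabla^jh|\lesssim\jx^{l-j}\max(1,\nu)^{-m},\\
|\nabla'^{\,i}b|\lesssim R^l\min(1,\nu)^{m-1}.
\end{gathered}
\end{equation}

Fix a non-zero $a\ge0$ in $C_c^\infty(0,1)$, and put $A(t)=\int a(\tau)e^{-\tau t}d\tau>0$. Writing $k=\sqrt{\lambda+\tau}$, define
\[
\zeta=e^{-\lambda t}\big(A(t)\nabla h-\zeta_1\big),\qquad\zeta_1=\int a(\tau)e^{-\tau t}\big(k\sin(kx_3)\nabla'b,\ \cos(kx_3)\Delta'b\big)\,d\tau .
\]
The field $\zeta$ decreases rapidly in $x$, is solenoidal, and has $\zeta_3=0$ on the wall. Since $e^{-\lambda t}\zeta_1$ solves the heat equation, $\p_t\zeta-\Delta\zeta$ is a gradient. Testing \eqref{weq} with $\zeta$ and using $w(0)=w(2)=0$, we get
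\begin{equation}\label{test}
\int_0^2\mathcal L_t(\zeta)\,dt=0,\qquad\mathcal L_t(\zeta)=\int_\om\big((F_0+F_1)\cdot\zeta-G:\nabla\zeta\big)+\int_{\p\om}N\cdot\zeta .
\end{equation}

\textit{The error terms.} Let $\gamma=\max(\kappa g(t),0)$. Let $D(t)$ be the sum of $\|F_1(t)\|_{L^2}$ and of $D_\varphi$ for $e^\varphi=\jx^\gamma$. By \eqref{G} and the finiteness of the energy,
\[
\|\jx^\gamma G\|_{L^1}\le E\|\jx^\gamma w\|_{L^2}.
\]
Hence $D\in L^2(0,2)$ by $\mathcal P(\kappa)$.

On the wall $N\cdot\zeta_1=0$. By \eqref{hb}, $|\zeta_1|+|\nabla\zeta_1|\lesssim\lambda R^{l-\gamma}\jx^\gamma$. By Plancherel's theorem in $x_3$, $\|\zeta_1\|_{L^2}\lesssim\lambda R^{l+1}$, and $\kappa g\le-1$ wherever $F_1\neq0$. Thus, for all $t$,
\[
|\mathcal L_t(\zeta_1)|\lesssim\lambda R^{l-\kappa g(t)}D(t).
\]
The term $F_1$ is orthogonal to $\nabla h$. For $t>t_1$ we have $\gamma\le l+\delta$, and \eqref{hb} with Cauchy--Schwarz on the wall gives
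\[
|\mathcal L_t(\nabla h)|\lesssim R^{l+2\delta-\gamma}D(t).
\]
For $t<t_1$ we have $\gamma\ge l+\delta$. So $M_P\in L^2(0,t_1)$, and $M_{P_t}=M_P$ by the induction hypothesis. In the same way \eqref{hb} gives
\[
|\mathcal L_t(\nabla h)-M_P(t)|\lesssim R^{l-\gamma}D(t).
\]
Inserting these bounds into \eqref{test}, we arrive at
\[
\Big|\int_0^{t_1}e^{-\lambda t}A(t)M_P(t)\,dt\Big|\lesssim\lambda\max_{0\le t\le2}e^{-\lambda t}R^{l+2\delta-\kappa g(t)} .
\]

\textit{Conclusion.} Link the two parameters by $\lambda=-\kappa g'(t_*)\log R$. Since $g$ is convex, the maximum is attained at $t_*$. The right side is then $\lambda R^{-\delta}e^{-\lambda t_*}\lesssim e^{-\lambda t_*}$. Consequently the entire function
\[
\Phi(\lambda)=\int_0^{t_*}e^{\lambda(t_*-t)}A(t)M_P(t)\,dt
\]
is bounded on the positive real axis. It is of exponential type and bounded for $\operatorname{Re}\lambda\le0$. By the Phragm\'en--Lindel\"of principle in the two right quadrants, it is bounded, hence constant. It tends to $0$ as $\lambda\to-\infty$, so $M_P=0$ almost everywhere on $(0,t_*)$. Since $t_*$ was arbitrary, the lemma follows.
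\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $I=\{t\in[0,2]:g(t)>0\}$. Outside $I$ we have $e^{\beta g}\le1$. So if $\beta$ is admissible and $\cN_\beta<\infty$, Theorem \ref{stokes} and \eqref{G} give, with $\varphi=g(t)\beta$,
\begin{equation}\label{loop}
\cN_\beta^2\lesssim\int_I\|\beta^{-1/2}e^\varphi H\|_{L^2}^2\,dt+C_*,\qquad\int_ID_\varphi^2\,dt\lesssim E^2\cN_\beta^2+C_* .
\end{equation}
Here $C_*$ depends only on the solutions and on an upper bound for $\beta$ in $B_{R_1}$. Fix $\beta_1\ge\beta_0$ and $0<\varepsilon\le\varepsilon_0$ so that $E^2(\beta_1^{-1}+\sqrt\varepsilon)$ is sufficiently small. In Steps 1 and 2, primes on radial functions denote $d/ds$.

\medskip
\textit{Step 1: $\mathcal P(\kappa)$ holds for every $\kappa$.} Assume $\mathcal P(\kappa)$. With $r_0=(\kappa+1)/\varepsilon_0$ and $R>1$, let
\[
\beta=\beta_1+\kappa\log(r_0+r)+\tfrac1{16}\log\big(r_0+\min(r,R)\big).
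\]
This weight is admissible, $\beta'\le\kappa+1$, and $\cN_\beta<\infty$. Fix $t\in I$. If $\mu\ge2(\kappa+1)$, then $\varphi'\le\mu/2$, and \eqref{aY} gives $\|e^\varphi a_Y\|\le2\|e^\varphi f_Y\|$. By \eqref{gain}, these modes contribute at most $CD_\varphi^2$ to \eqref{Hest}.

Finitely many modes remain. Put $\gamma=\kappa g(t)$. By \eqref{gain} and $\mathcal P(\kappa)$, the norm $\|(1+r)^{\gamma+1/4}f_Y\|$ is square integrable on $I$. We claim that
\begin{equation}\label{low}
\|(1+r)^{\gamma+1/16}a_Y\|\le C(\kappa)\|(1+r)^{\gamma+1/4}f_Y\| .
\end{equation}
If $\mu\ge\gamma+\frac18$, this follows from \eqref{aY} and Young's inequality. Otherwise $l<\gamma$, so Lemmas \ref{probe} and \ref{ell} give
\begin{equation}\label{outer}
a_Y(s)=-\mu\int_s^\infty e^{\mu(\sigma-s)}f_Y(\sigma)\,d\sigma .
\end{equation}
In this case $\gamma+\frac14-\mu>\frac18$. Young's inequality, applied to \eqref{outer} for $s\ge0$ and to \eqref{aY} for $s<0$, again gives \eqref{low}.

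Now \eqref{loop} yields $\cN_\beta^2\lesssim E^2\beta_1^{-1}\cN_\beta^2+C$, with $C$ independent of $R$. We absorb the first term and let $R\to\infty$. This proves $\mathcal P(\kappa+\frac1{16})$.

\medskip
\textit{Step 2: exponential decay.} For $\kappa>0$ let
\[
\beta(r)=\beta_1+\varepsilon\int_0^r\big(1+\sqrt{\varepsilon\sigma/\kappa}\big)^{-2}d\sigma .
\]
This weight is admissible and grows like $\kappa\log r$, so $\cN_\beta<\infty$ by Step 1. A direct computation gives
\begin{equation}\label{beta}
\beta''=\beta'\sqrt{\beta'/(\varepsilon r)}\le\beta',\qquad\text{and hence}\qquad\beta'\le\beta .
\end{equation}
For almost every $t\in I$, each $f_Y$ belongs to $L^2$ with every polynomial weight in $r$, and \eqref{outer} holds. So the same is true of each $a_Y$. Put $\psi=\varphi+\frac14\log(1+r/\mu)$. Then $\psi''\ge\varphi''$ and $0\le\psi'-\varphi'\le\frac14$. Since $a_Y'+\mu a_Y=\mu f_Y$, the identity \eqref{ode} with $A=e^\psi a_Y$ and $d=\mu-\psi'$ gives
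\[
\int\frac{(\mu-\psi')^2+\varphi''}{\mu^2}\,(1+r/\mu)^{1/2}\,e^{2\varphi}a_Y^2\,ds\le\int e^{2\psi}f_Y^2\,ds .
\]
Where $|\mu-\psi'|\ge\mu/4$, the coefficient of $e^{2\varphi}a_Y^2$ is at least $\frac1{16}$. Elsewhere $\mu\approx\varphi'=g\beta'$, because $\mu\ge\frac12$. There, by \eqref{beta}, the reciprocal of the coefficient is at most
\[
C\,\frac{(\varphi')^2}{\varphi''}\Big(\frac{\varphi'}r\Big)^{1/2}=Cg^{3/2}\sqrt\varepsilon\,\beta'\le C\sqrt\varepsilon\,\beta .
\]
Summing over $Y$ and using \eqref{Hest} and \eqref{gain}, we get
\[
\|\beta^{-1/2}e^\varphi H\|_{L^2}^2\lesssim(\beta_1^{-1}+\sqrt\varepsilon)D_\varphi^2 .
\]
By \eqref{loop}, $\cN_\beta$ is bounded independently of $\kappa$. Letting $\kappa\to\infty$, we conclude that
\[
e^{\varepsilon r/2}w\in L^2\big(\om\times(0,\tfrac16)\big).
\]
All spatial derivatives of $w$ are bounded for $x_3\ge R_1$. Interpolation therefore gives $|\nabla^jw(x,t)|\le C_j\|w(t)\|_{L^2(B_1(x))}^{1/2}$ for $x_3\ge R_1+1$. So there is $c\in(0,1]$ with
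\begin{equation}\label{expo}
e^{5cr}\nabla^jw\in L^2\big(\{x_3>R_1+1\}\times(0,\tfrac16)\big),\qquad0\le j\le5 .
\end{equation}

\medskip
\textit{Step 3: super-exponential decay in $x_3$.} Let $R=\Lambda^M$, where $M\ge3$ is an absolute constant chosen below and $\Lambda$ is large. We use the weight \eqref{tilt}, where $\ell$ has bounded support and $\ell=\Lambda$ for $r\le r_1$. Such an $\ell$ exists for every $r_1$, since it may decrease slowly in $\log r$. Let $\chi(x_3)$ be a cut-off which vanishes for $x_3\le R$ and equals $1$ for $x_3\ge R+1$. Put
\[
V=\chi(x_3)\theta(12t)\,w,\qquad\mathcal Y=\|e^\varphi L\Delta V\|+\|e^\varphi L\nabla\Delta V\|,\qquad\mathcal Z=\sum_{j\le4}\|e^\varphi\nabla^jV\| .
\]
In the region considered, $L\Delta w=-\curl\curl(u_1\cdot\nabla w+w\cdot\nabla u_2)$. Since $\varphi-4cr$ is bounded above, \eqref{expo} shows that $\mathcal Y$ and $\mathcal Z$ are finite. Where derivatives fall on the cut-offs we have $\varphi\le4cr+\Lambda(R+1)$. So \eqref{small} and \eqref{expo} give
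\[
\mathcal Y\lesssim\delta_0\mathcal Z+C_1e^{\Lambda(R+1)} .
\]
Here and below, $C_1$ denotes constants independent of $\Lambda$ and $r_1$.

Applying \eqref{t1} to $\nabla\Delta V$ and $\Delta V$, we get
\[
\|e^\varphi\nabla^2\Delta V\|+\|e^\varphi\sqrt b\,\nabla\Delta V\|+\|e^\varphi b\,\Delta V\|\lesssim\mathcal Y .
\]
Using \eqref{t2} when $g(12t)\ge0$ and \eqref{expo} at the other times, we get
\[
\|e^\varphi V\|\le C_1\|e^\varphi\sqrt r\,\Delta V\|+C_1 .
\]
Recall that $|\nabla\varphi|\lesssim\Lambda$ and $b\ge cr\ge cR$. Integration by parts then gives, for an absolute exponent $C$,
\begin{align*}
\mathcal Z&\lesssim\|e^\varphi\nabla^2\Delta V\|+\Lambda^C\big(\|e^\varphi\nabla\Delta V\|+\|e^\varphi\Delta V\|+\|e^\varphi V\|\big)\\
&\lesssim(1+C_1\Lambda^CR^{-1/2})\,\mathcal Y+C_1\Lambda^C .
\end{align*}
Fix $M>2C$. Since $\delta_0$ is small, we obtain $\mathcal Z\le e^{2\Lambda R}$ for all large $\Lambda$, uniformly in $r_1$.

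Let $r_1\to\infty$ and put $\tau=\frac1{72}$, so that $g(12t)\ge\frac12$ on $[0,\tau]$. For large $z$, choose $\Lambda$ with $\Lambda^M=z/8$. Then
\begin{equation}\label{super}
\sum_{j\le4}\|\nabla^jw\|_{L^2(\{x_3>z\}\times(0,\tau))}\le e^{2\Lambda R-\Lambda z/2}=\exp\big(-2(z/8)^{1+1/M}\big).
\end{equation}

\medskip
\textit{Step 4: vanishing far from the wall.} We use Lemma \ref{flat} with the absolute exponent $p=1+\frac1{2M}$. Let $\chi$ now be a smooth function with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. For a large fixed $B$, put
\[
V=\chi\big((\tau-t)^2x_3^p/B\big)\,w,\qquad0\le t\le\tau .
\]
By \eqref{super}, all the weighted norms below are finite for every $\Lambda$. Where derivatives fall on the cut-off we have $\varphi\le x_3^p+2\Lambda B$, and these derivatives grow at most polynomially in $x_3$. By \eqref{small},
\[
|L\curl w|\lesssim\delta_0(|\nabla\curl w|+|\nabla w|+|w|).
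\]
Apply \eqref{f1} to $\curl V$ and \eqref{f2} to $V$. For $\mathcal X=\|e^\varphi V\|+\|e^\varphi\nabla V\|+\|e^\varphi\nabla\curl V\|$ we find
\[
\mathcal X\lesssim\delta_0\mathcal X+C_1\Lambda e^{2\Lambda B}.
\]
We absorb the first term and let $\Lambda\to\infty$. It follows that $w=0$ where $(\tau-t)^2x_3^p>3B$. In particular, $U=0$ on $\{x_3>R_2\}\times(0,\tau/2)$ for some $R_2$.

\medskip
\textit{Step 5: conclusion.} By (F4), both solutions are smooth on an open set of times of full measure. On each interval of this set inside $(0,\tau/2)$, (F5) gives $U=0$ in all of $\om$. By weak continuity, $U(t)=0$ for every $t\in[0,\tau/2]$.

In the original variables, we have shown that $u_1=u_2$ on $[T-\delta,T]$ for some $\delta>0$. Let $T_*$ be the infimum of the times $s\ge0$ such that $u_1=u_2$ on $[s,T]$. Weak continuity gives $u_1(T_*)=u_2(T_*)$. If $T_*>0$, the same argument with final time $T_*$ contradicts the definition of $T_*$. Hence $T_*=0$.
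\end{proof}

\end{document}
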